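\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bq}{\mathbf q}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\mosc}{mosc}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
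\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\title[Curvature oscillation and isometric immersions]{Curvature oscillation and isometric immersions of bounded mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C42; Secondary 53C20, 53C21}
\keywords{Isometric immersions, mean curvature, Dini mean oscillation, ternary quartics}
\begin{document}
\begin{abstract}
A complete manifold with bounded Ricci curvature, positive injectivity
radius, and Ricci tensor of Dini mean oscillation embeds isometrically in
a Euclidean space with bounded second fundamental form. In every
dimension $n\ge3$ the Dini condition is sharp, even under bounded full
curvature: for each modulus that violates it, we construct a metric on
$\R^n$ whose curvature has that mean oscillation and which has no
isometric immersion of bounded mean curvature into a Hilbert space.
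Pointwise continuity behaves differently. In dimension three there is a
counterexample whose curvature has modulus $|\log r|^{-3/5}$, while the
modulus $|\log r|^{-\alpha}$ guarantees an embedding for $\alpha>11/12$.
\end{abstract}
\maketitle

\section{Introduction}

Cheng \cite{Cheng1} showed that bounded curvature and positive injectivity
radius do not guarantee a Euclidean isometric immersion of bounded mean
curvature. This paper asks how much continuity of the curvature restores
such an immersion. We give the exact answer in all dimensions $n\ge3$ when
continuity is measured in the mean. We also show that for three-manifolds
the pointwise question has a different answer.

We denote Euclidean and Hilbert metrics by $\delta$, the second fundamental
form by $A$, and the mean curvature vector by $H=n^{-1}\tr_gA$. Tensor
norms are Hilbert--Schmidt norms. A \emph{modulus} is a continuous,
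concave, nondecreasing function $\omega\not\equiv0$ on $[0,\infty)$ with
$\omega(0)=0$. It is \emph{Dini} if $\int_0^1\omega(t)\,\dd t/t<\infty$.
For $0<\alpha\le1$ put
\[
 \omega_\alpha(t)=\bigl(\log(e^2/\min\{t,1\})\bigr)^{-\alpha}.
\]
None of these moduli is Dini. Let $T$ be a tensor field, let $r$ be at most
the injectivity radius, and let $T^x(y)$ be the radial parallel transport
of $T(y)$ to $x$. The oscillation and the mean oscillation of $T$ are
\[
 \osc T(r)=\sup_x\sup_{B(x,r)}|T^x-T(x)|,\qquad
 \mosc T(r)=\sup_x\inf_{T_0}\frac1{\operatorname{vol}B(x,r)}
 \int_{B(x,r)}|T^x-T_0|.
\]

\begin{theorem}\label{thm:negative}
Let $n\ge3$. There is a smooth complete metric $G$ on $\R^n$ with
\[
 0.9\delta\le G\le1.1\delta,\qquad \sup|\Rm_G|\le1,\qquad\inj(\R^n,G)\ge1,
\]
which has no $C^2$ isometric immersion of bounded mean curvature into any
Hilbert space, and which satisfies a prescribed one of the following
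conditions for $0<r\le1$:
\begin{enumerate}
\item[(a)] $\mosc\Rm_G(r)\le\omega(r)$, where $\omega$ is any given
modulus that is not Dini;
\item[(b)] $\osc\Rm_G(r)\le\omega_{3/5}(r)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:positive}
Let $(M^n,g)$, $n\ge2$, be smooth, connected, and complete, with bounded
Ricci curvature and positive injectivity radius. Suppose that one of the
following holds for all small $r$:
\begin{enumerate}
\item[(a)] $\mosc\Ric_g(r)\le\omega(r)$ for a Dini modulus $\omega$;
\item[(b)] $n=3$ and $\osc\Ric_g(r)\le C\omega_\alpha(r)$ for some
$\alpha>11/12$ and $C<\infty$.
\end{enumerate}
Then $(M,g)$ has a smooth proper isometric embedding with bounded second
fundamental form into a Euclidean space whose dimension depends only on $n$.
\end{theorem}

Contraction commutes with parallel transport, so the two theorems combine
as follows.

\begin{corollary}\label{cor:criterion}
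Consider complete $n$-manifolds with bounded curvature and positive
injectivity radius.
\begin{enumerate}
\item[(a)] Let $n\ge3$ and let $\omega$ be a modulus. All those with
$\mosc\Rm=O(\omega)$ have a Euclidean isometric embedding of bounded mean
curvature if and only if $\omega$ is Dini.
\item[(b)] Let $n=3$, and let $\alpha_3$ be the infimum of the exponents
$\alpha$ for which all those with $\osc\Rm=O(\omega_\alpha)$ have such an
embedding. Then $3/5\le\alpha_3\le11/12$.
\end{enumerate}
\end{corollary}

Thus the pointwise threshold in dimension three is neither the Dini
exponent $1$ nor the square-Dini exponent $1/2$. We have not determined
its exact value. We also make no claim that the Dini condition is
necessary for surfaces.

The question goes back to Problem~52 of Yau \cite[p.~681]{Yau1982}, which
assumes bounded Ricci curvature and positive injectivity radius. Cheng gave
counterexamples with unbounded full curvature for $n\ge4$ \cite{Cheng2},
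and with bounded full curvature for $n\ge2$ \cite[Theorem~1.1]{Cheng1}.
The latter theorem is the closest earlier result. It concerns
finite-dimensional targets and gives no control of the oscillation of the
curvature. On the positive side, the embedding theorems of Nash, Jacobowitz,
and G\"unther \cite{Nash1956,Jacobowitz1972,Guenther1989} cover metrics of
class $C^{2,\gamma}$, and Petrunin's uniform theorem \cite{Petrunin2024}
assumes bounds on all derivatives of the curvature. Dini mean oscillation
is a familiar hypothesis in elliptic theory \cite{DongKim2017}.

Our obstruction is three-dimensional. Let $Q$ be a nonnegative quadratic
form on symmetric matrices with $Q(\xi\otimes\xi)=0$. For a map $F$ with
bounded Hessian, one can pass to a fine periodic family of slabs normal to
$\xi$ with almost no loss in $Q(D^2F)$. We exhibit two such forms which
differ by a component of the curvature and an error $O(b^3)$. We raise the
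curvature by $a$ on slabs adapted to one form and lower it again on slabs
adapted to the other. Each such cycle increases $Q(D^2F)$ by a multiple of
$a$, provided that $b^3\ll a$. A cycle takes about $b^{-2}$ steps, so the
gain per step is about $a^{5/3}$. This is the origin of the exponent $3/5$.

The descent through nested scales is in the tradition of
\cite{BuragoKleiner1998,McMullen1998,Takac2025,Cheng1}, and Tak\'a\v c
already treats Hilbert-valued maps in the Jacobian problem. Our two forms
are a quantitative instance of a phenomenon found by Delzell
\cite{Delzell1982}: sum-of-squares representations of nonnegative quartics
cannot be chosen continuously.

The embeddings come from a Nash iteration which keeps track of the inner
products of the second derivatives. Without the Dini condition, changes of
coordinates control these inner products from above. Hilbert's theorem on
ternary quartics then allows us to restore the lower bound by adding spirals.

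Sections~\ref{sec:forms}--\ref{sec:obstruction} prove
Theorem~\ref{thm:negative}. Section~\ref{sec:iteration} sets up the
iteration, Section~\ref{sec:local} solves the local problem, and
Section~\ref{sec:global} proves Theorem~\ref{thm:positive}.
Appendix~\ref{app:multiplier} contains a Fourier multiplier estimate.
Constants in $\lesssim$ and $O(\cdot)$ depend only on $n$, $\omega$, and
fixed cutoff functions, unless stated otherwise.

\section{A sum-of-squares obstruction}\label{sec:forms}

Let $\cH$ be a real Hilbert space. For a symmetric $3\times3$ matrix $B$
with entries in $\cH$ and a symmetric tensor field $h$ on $\R^3$, put
\[
 (\cof B)_{mp}=\tfrac12\epsilon_{mij}\epsilon_{pkl}B_{ik}\cdot B_{jl},
 \qquad
 \cC(h)_{mp}=-\tfrac12\epsilon_{mij}\epsilon_{pkl}\partial_i\partial_kh_{jl},
\]
where $\epsilon$ is the alternating symbol and repeated indices are summed.
For $F:\R^3\to\cH$ write $F^*\delta=(\partial_iF\cdot\partial_jF)$. Third
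derivatives cancel in $\cC(F^*\delta)$, leaving
\begin{equation}\label{eq:cof}
 \cC(F^*\delta)=\cof D^2F.
\end{equation}
By mollification this holds in distributions for $F\in C^2$. The operator
$\cC$ is the linear part of the curvature. In schematic notation,
\begin{equation}\label{eq:curv}
 R_{ijkl}(g)=\epsilon_{ijm}\epsilon_{klp}\cC(g)_{mp}+g^{-1}*Dg*Dg.
\end{equation}

For $0<b\le1$ define
\begin{align*}
 Q_b^+(B)={}&|B_{11}+17B_{22}-131bB_{23}-148b^2B_{33}|^2\\
 &+140|B_{12}|^2+205|B_{22}+bB_{23}|^2,\\
 Q_b^-(B)={}&|B_{11}+7B_{22}+29bB_{23}-228b^2B_{33}|^2\\
 &+160|B_{12}-bB_{13}|^2+445|B_{22}-5bB_{23}+4b^2B_{33}|^2.
\end{align*}
We use the same notation for real matrices $B$.

\begin{lemma}\label{lem:forms}
There is a symmetric matrix $\Psi_b$ with $|\Psi_b|\lesssim1$ and
$(\Psi_b)_{33}=20$ such that
\begin{equation}\label{eq:difference}
 Q_b^+(B)-Q_b^-(B)=\Psi_b:\cof B+O(b^3|B|^2).
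\end{equation}
For each sign there are unit vectors $\xi_i^\pm$ and symmetric matrices
$E_i^\pm$, $i=1,2,3$, with
\[
 Q_b^\pm(\xi_i^\pm\otimes\xi_i^\pm)=0,\qquad E_i^\pm\xi_i^\pm=0,\qquad
 |E_i^\pm|\lesssim1,\qquad\sum_iE_i^\pm=b^2e_3\otimes e_3.
\]
\end{lemma}

\begin{proof}
Expanding the squares gives
\begin{align*}
 Q_b^+-Q_b^-={}&20(B_{11}\cdot B_{22}-|B_{12}|^2)
 +320b(B_{12}\cdot B_{13}-B_{11}\cdot B_{23})\\
 &+160b^2(B_{11}\cdot B_{33}-|B_{13}|^2)
 -5400b^2(B_{22}\cdot B_{33}-|B_{23}|^2)\\
 &+69800b^3B_{23}\cdot B_{33}-37200b^4|B_{33}|^2.
\end{align*}
The four parentheses are the entries $33$, $23$, $22$, and $11$ of
$\cof B$. This proves \eqref{eq:difference}.

For $\xi=(bu,bv,1)$, the form $Q_b^+$ vanishes on $\xi\otimes\xi$ when
$(u,v)$ is $(\pm\sqrt{148},0)$ or $(0,-1)$. The form $Q_b^-$ vanishes when
$(u,v)$ is $(\pm\sqrt{192},1)$ or $(0,4)$. Let $\xi_i^\pm$ be the
corresponding unit vectors. For either sign the three vectors
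$\hat\xi_i=(u_i,v_i,1)$ form a basis. Each symmetric product of two
members of the dual basis annihilates some $\hat\xi_i$. Hence
$e_3\otimes e_3=\sum_i\hat E_i$ with $\hat E_i\hat\xi_i=0$. Take
$E_i=D_b\hat E_iD_b$, where $D_b=\operatorname{diag}(1,1,b)$.
\end{proof}

Fix a smooth radial probability density $\varphi$ which is positive exactly
on the open unit ball, and put $\varphi_r=r^{-3}\varphi(\cdot/r)$. The next
lemma passes from one scale to a smaller one.

\begin{lemma}\label{lem:descent}
Let $F\in C^2(\R^3,\cH)$ satisfy $|D^2F|\le K$, and write
$B(x,r)=(\varphi_r*D^2F)(x)$. Let $x\in\R^3$ and $0<r'\le P\le r$.
\begin{enumerate}
\item[(a)] Let $Q=Q_b^\pm$, let $\xi$ be a unit vector with
$Q(\xi\otimes\xi)=0$, and let $\eta>0$. There is $y$ with $|y-x|\le r$ and
$\dist(\xi\cdot y,P\Z)\le\eta$ such that
\[
 Q(B(y,r'))\ge Q(B(x,r))-CK^2P/r.
\]
\item[(b)] For each sign there is $y$ with $|y-x|\le r$ such that
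\[
 Q_b^\pm(B(y,r'))\ge Q_b^\mp(B(x,r))
 \pm\Psi_b:(\varphi_r*\cC(F^*\delta))(x)-CK^2(b^3+P/r).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Adding an affine map to $F$ changes neither $D^2F$ nor, by \eqref{eq:cof},
$\cC(F^*\delta)$. So assume $DF(x)=0$. Put $F'=\varphi_{r'}*F$. On the ball
$|y-x|\le r$ we have $|DF|+|DF'|\lesssim Kr$ and $|DF'-DF|\le Kr'$.

Let $\rho\ge0$ be smooth and $P$-periodic with mean one, and set
$w(y)=\varphi_r(x-y)\rho(\xi\cdot y)$. Write $\rho-1=\vartheta'$ with
$|\vartheta|\le P$. Integration by parts gives $\int w=1+O(P/r)$.

Let $q$ be one of the three linear forms whose squared norms add up to $Q$.
Since $q(\xi\otimes\xi)=0$, the function $q(D^2F')$ is a sum of two terms
$\partial_\tau U$. Here $\tau\perp\xi$ is a unit vector and $U$ is a
directional derivative of $F'$, with $|U|\lesssim Kr$ and $|DU|\lesssim K$
on the ball. Integrating by parts along $\tau$ and then along $\xi$,
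\[
 \int\varphi_r(x-y)\vartheta'(\xi\cdot y)\,\partial_\tau U\,\dd y
 =\int\vartheta(\xi\cdot y)\,
 \partial_\xi\bigl(U\,\partial_\tau[\varphi_r(x-y)]\bigr)\,\dd y=O(KP/r).
\]
One integration by parts also gives
$\int\varphi_r(x-y)D^2(F'-F)\,\dd y=O(Kr'/r)$. Therefore
$q(B(x,r))=\int w\,q(B(y,r'))\,\dd y+O(KP/r)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:jensen}
 Q(B(x,r))\le\int w(y)\,Q(B(y,r'))\,\dd y+CK^2P/r.
\end{equation}
Choosing $\rho$ supported within distance $\eta$ of $P\Z$ proves (a).

For (b), use \eqref{eq:jensen} with $\rho=1$ and $Q=Q_b^\mp$, and then
\eqref{eq:difference}. On the ball,
$|F'^*\delta-F^*\delta|\lesssim K^2rr'$. Hence \eqref{eq:cof} and two
integrations by parts give
\[
 \int\varphi_r(x-y)\cof B(y,r')\,\dd y
 =(\varphi_r*\cC(F^*\delta))(x)+O(K^2r'/r).
\]
Take $y$ to maximize $Q_b^\pm(B(\cdot,r'))$ on the closed ball.
\end{proof}

\section{Metrics with small curvature oscillation}\label{sec:metric}

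We construct a perturbation $h$ of $\delta$ supported in the unit ball of
$\R^3$. It is described by a finite list of \emph{cycles}. Cycle $c$ has
an amplitude $a_c\in(0,1]$ and an integer $k_c\ge1$, nondecreasing in $c$.
With $b=b_c=1/k_c$ in Lemma~\ref{lem:forms}, it consists of the following
steps, in this order:
\begin{enumerate}
\item $3k_c^2$ \emph{slab steps}, which run $k_c^2$ times through the
three pairs $(\xi_i^-,a_cE_i^-)$;
\item a \emph{switch step};
\item $3k_c^2$ slab steps, which run $k_c^2$ times through the pairs
$(\xi_i^+,-a_cE_i^+)$;
\item a second switch step.
\end{enumerate}
Number all steps consecutively, starting from an index $j_0$. Let
$(\xi_j,E_j)$ be the pair of step $j$, with $(\xi_j,E_j)=(e_3,0)$ at a
switch, and put $T_j=\sum_{i<j}E_i$. During cycle $c$ we have
$|E_j|+|T_j|\lesssim a_c$. Moreover,
\begin{equation}\label{eq:switch}
 T_j=a_c\,e_3\otimes e_3\ \text{ at its first switch},\qquad
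 T_j=0\ \text{ at its second switch}.
\end{equation}

Each step also has positive scales satisfying
\[
 r_{j_0}\le1/3,\qquad 3r_{j+1}=\eta_j\le P_j\le r_j/4,
\]
and a smooth $P_j$-periodic function $f_j$ of mean zero, with $|f_j|\le1$
and $f_j=1$ on $[-2\eta_j,2\eta_j]$. Put $X_{j_0}=\{0\}$. Let $X_{j+1}$
consist of the points $y$ with $\dist(y,X_j)\le r_j$ which, if $j$ is a
slab step, also satisfy $\dist(\xi_j\cdot y,P_j\Z)\le\eta_j$. Choose smooth
cutoffs $0\le\chi_j\le1$, equal to one within distance $2r_j$ of $X_j$,
supported within distance $3r_j$, and with $|D^s\chi_j|\lesssim r_j^{-s}$
for $s\le3$. These choices give
\begin{equation}\label{eq:nested}
 \chi_i=1\quad\text{and}\quad f_i(\xi_i\cdot y)E_i=E_i
 \qquad\text{on }\supp\chi_j,\quad i<j.
\end{equation}

Since $E_j\xi_j=0$, there is a symmetric matrix $V_j$ with $|V_j|=2|E_j|$
and $\cC(\Theta(\xi_j\cdot y)V_j)=\Theta''(\xi_j\cdot y)E_j$ for all
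$\Theta$. Indeed, rotate $\xi_j$ to $e_3$ and take $V_{11}=-2E_{22}$,
$V_{22}=-2E_{11}$, $V_{12}=2E_{12}$. Let $\Theta_j$ be the periodic
solution of $\Theta_j''=f_j$ with mean zero, and define
\[
 h_j=\chi_j\,\Theta_j(\xi_j\cdot y)V_j,\qquad h=\sum_jh_j.
\]
The product rule gives $\cC(h_j)=\chi_jf_j(\xi_j\cdot y)E_j+Z_j$, with
\begin{equation}\label{eq:hj}
 |D^sh_j|\lesssim P_j^{2-s}\quad(s\le2),\qquad
 |Z_j|\lesssim P_j/r_j,\qquad|DZ_j|\lesssim1/r_j.
\end{equation}

\begin{lemma}\label{lem:blocks}
Let $\omega\le1$ be a modulus that is not Dini in case \textup{(a)}, and
let $\omega=\omega_{3/5}$ in case \textup{(b)}. For every sufficiently
small $\eps>0$ and every $\Lambda\ge1$, the parameters can be chosen so that
\begin{equation}\label{eq:parameters}
 k_c^3a_c\ge\Lambda,\qquad\sum_ca_c\ge\Lambda,\qquad\sum_jP_j/r_j\le1,
\end{equation}
and $\|h\|_{C^1}+\sup|R_{ijkl}(\delta+h)|\lesssim\eps$. In addition, on
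Euclidean balls of radius $t$ the functions $R_{ijkl}(\delta+h)$ have mean
oscillation $O(\eps\omega(t))$ in case \textup{(a)}, and oscillation
$O(\eps\omega(t))$ in case \textup{(b)}. The implied constants do not
depend on $\eps$ or $\Lambda$.
\end{lemma}

\begin{proof}
Put
\[
 W=\sum_j\chi_jf_j(\xi_j\cdot y)E_j,\qquad
 \Sigma(t)=\sum_j\frac{\min\{P_j,t\}}{r_j}.
\]
By \eqref{eq:nested}, the part of $W$ with indices $j>l$ is, at each point,
either zero or
\begin{equation}\label{eq:tail}
 T_i-T_{l+1}+\chi_if_iE_i,
\end{equation}
where $i$ is the last index with $\chi_i\ne0$ there. In particular
$|W|\lesssim\max a_c$. By \eqref{eq:hj}, the fields $h$, $Dh$, and
$\sum Z_j$ are $O(\Sigma(1))$ and oscillate by $O(\Sigma(t))$ over distance
$t$. In view of \eqref{eq:curv}, it suffices to arrange the first two
inequalities in \eqref{eq:parameters}, the bounds $a_c\le\eps$ and
$\Sigma(t)\lesssim\eps\omega(t)$, and the asserted oscillation bound for $W$.

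\emph{Case \textup{(a)}.} Take $\lceil\Lambda/\eps\rceil$ cycles with
$a_c=\eps$ and $k_c=\lceil(\Lambda/\eps)^{1/3}\rceil$. Let $\kappa$ be
$\eps$ divided by the total number of steps. Start with $r_{j_0}=1/3$ and
choose the scales successively. Since $\omega$ is concave and not Dini,
$\omega(t)/t\to\infty$ as $t\to0$. Given $r_j$, we can therefore choose
$P=P_j\le r_j/4$ with $P/r_j\le\kappa\omega(P)$. Concavity and monotonicity
give $\min\{P,t\}/r_j\le\kappa\omega(t)$ for all $t$. Hence
$\Sigma\le\eps\omega$.

Define
\[
 \beta(s)=\min\Bigl\{1,\ \kappa\int_{\min\{|s|,P/8\}}^{P/8}
 \omega(t)\frac{\dd t}t\Bigr\}.
\]
This function equals one near zero because the Dini integral diverges, and
$|s\beta'(s)|\le\kappa\omega(|s|)$. On an interval of length $2t$ at
distance at least $t$ from zero, it oscillates by at most
$2\kappa\omega(t)$. Any other interval of that length lies in $[-3t,3t]$,
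and
\[
 \int_{-3t}^{3t}|\beta-\beta(3t)|\le2\int_0^{3t}s|\beta'(s)|\,\dd s
 \lesssim\kappa t\omega(t).
\]
Thus $\beta$ has mean oscillation $O(\kappa\omega(t))$ on all such
intervals. Likewise $\int\beta\lesssim\kappa P\omega(P)$. Mollify $\beta$
on a scale so small that these properties persist, and put
\[
 f_j(s)=\sum_{m\in\Z}\bigl(\beta(s-mP)-\beta(s-mP-P/2)\bigr).
\]
Choose $\eta_j$ small enough that $f_j=1$ on $[-2\eta_j,2\eta_j]$.

On a ball of radius $t\le P$, the mean oscillation of
$\chi_jf_j(\xi_j\cdot y)$ is $O(\kappa\omega(t)+t/r_j)=O(\kappa\omega(t))$.
On a ball of radius $t\ge P$, the average of its absolute value is
$O(\kappa\omega(P))$. Summing over the steps proves the bound for $W$.

\emph{Case \textup{(b)}.} Take $j_0$ large in terms of $\eps$ and
$\Lambda$. Put $r_j=(j!)^{-4}$, $P_j=48r_{j+1}$, and $f_j(s)=f(s/P_j)$,
where $f$ is a fixed smooth $1$-periodic function of mean zero with
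$|f|\le1$ and $f=1$ on $[-1/8,1/8]$. Then $\omega(P_j)$ is comparable to
$\mu_j=(j\log j)^{-3/5}$. Give a cycle that starts at step $j$ the
parameters
\[
 a_c=\eps\mu_j,\qquad k_c=\lceil(\Lambda/a_c)^{1/3}\rceil.
\]
Its length is at most $C_{\eps,\Lambda}(j\log j)^{2/5}\le j$. Therefore
$a_c\ge\eps C_{\eps,\Lambda}^{-1}\sum_i(i\log i)^{-1}$, where $i$ runs over
the steps of the cycle. Since $\sum(i\log i)^{-1}$ diverges, finitely many
cycles give $\sum a_c\ge\Lambda$. The length bound also gives
$|E_j|+|T_j|\lesssim\eps\mu_j$ at every step.

Given $t>0$, let $l\ge j_0$ be the largest integer with $P_l\ge t$, or put
$l=j_0-1$ if there is none. Then $\mu_l\lesssim\omega(t)$. Over distance
$t$, the terms of $W$ with $j\le l$ oscillate by at most
$C\eps\sum_{j\le l}\mu_jP_l/P_j\lesssim\eps\mu_l$. The remaining part is
$O(\eps\mu_l)$ by \eqref{eq:tail}. Finally,
\[
 \Sigma(t)\le\sum_{j_0\le j\le l}P_l/r_j+\sum_{j>l}P_j/r_j
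 \lesssim l^{-3}\le\eps\mu_l.\qedhere
\]
\end{proof}

\section{The immersion obstruction and products}\label{sec:obstruction}

We now follow the cycles with Lemma~\ref{lem:descent}.

\begin{proposition}\label{prop:obstruction}
Let $h$ be as in Section~\ref{sec:metric} and satisfy
\eqref{eq:parameters}. Suppose that $F\in C^2(\R^3,\cH)$ has $|D^2F|\le K$,
with $K\ge1$, and that $F^*\delta=\delta+h$ on the unit ball. Then
$\Lambda\lesssim K^2$.
\end{proposition}

\begin{proof}
We choose points $x_j\in X_j$, starting at the origin, and follow the
number $Q(B(x_j,r_j))$ for a current form $Q$. Cycle $c$ begins with
$Q=Q_{b_c}^-$. At step $j$, apply Lemma~\ref{lem:descent} with
$(x,r,P,r')=(x_j,r_j,P_j,r_{j+1})$ and set $x_{j+1}=y$.

At a slab step use part (a), with $\xi=\xi_j$ and $\eta=\eta_j$. The form
is unchanged, and the number decreases by at most $CK^2P_j/r_j$.

At a switch use part (b), which reverses the sign of the form. On the ball
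$|y-x_j|<r_j$, we have $\cC(h_i)=E_i$ for $i<j$ by \eqref{eq:nested}. Also
$h_j=0$. For $i>j$, two integrations by parts and \eqref{eq:hj} give
$|\varphi_{r_j}*\cC(h_i)|\lesssim P_i^2/r_j^2$. Hence
\[
 (\varphi_{r_j}*\cC(F^*\delta))(x_j)=T_j+O(P_j/r_j).
\]
By \eqref{eq:switch}, the curvature term in part (b) contributes $20a_c$ at
the first switch and zero at the second, up to these errors.

Between cycles, replace $Q_{b_c}^-$ by $Q_{b_{c+1}}^-$. This costs at most
$CK^2(b_c-b_{c+1})$, and these costs telescope. The number being followed
always lies in $[0,CK^2]$. Adding the inequalities and using
$b_c^3\le a_c/\Lambda$, we obtain
\[
 (20-CK^2/\Lambda)\sum_ca_c\lesssim K^2.
\]
So either $\Lambda\le CK^2$, or $\Lambda\le\sum_ca_c\lesssim K^2$.
\end{proof}

The following observation is used here and in Section~\ref{sec:global}. If
a metric is $C^1$-close to $\delta$, parallel transport along a geodesic of
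length $r$ differs from the coordinate identity by $O(r)$. Thus the
intrinsic and coordinate oscillations of a tensor $T$ bound each other, up
to constant factors, a bounded change of radius, and an error
$O(r\sup|T|)$. The same is true of mean oscillations. The error is harmless
because $r\lesssim\omega(r)$ for $r\le1$.

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
In case (a) replace $\omega$ by $\min\{\omega,1\}$. Fix a small $\eps$, and
let $h^{(\Lambda)}$ be given by Lemma~\ref{lem:blocks} for
$\Lambda=1,2,\ldots$. Define
\[
 g=\delta+\sum_\Lambda h^{(\Lambda)}(\,\cdot-10\Lambda e_1)
 \quad\text{on }\R^3,\qquad
 G=g\oplus\delta\quad\text{on }\R^3\times\R^{n-3}.
\]
The sum is locally finite, and a ball of radius two meets at most one of
the supports. For small $\eps$, the lemma and the preceding observation give
the metric comparison, the curvature bound, and condition (a) or (b).
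The metric comparison implies completeness.

The Christoffel symbols are $O(\eps)$. Along a unit-speed geodesic of length
at most two, the coordinate velocity therefore changes by $O(\eps)$, so the
geodesic is not a loop. Sectional curvatures are at most one.
Klingenberg's lemma \cite[Chapter~6]{Petersen2016} now gives $\inj(G)\ge1$.

Let $F:(\R^n,G)\to\cH$ be a $C^2$ isometric immersion with bounded $H$.
The Gauss equation $\Scal_G=n^2|H|^2-|A|^2$ holds for $C^2$ immersions by
mollification, as in \cite[Lemma~4.3]{Cheng1}; that argument is independent
of the target dimension. Thus $A$ is bounded, and so is
$\partial_i\partial_jF=A_{ij}+\Gamma_{ij}^k\partial_kF$. Restrict $F$ to
$\R^3\times\{0\}$ and apply Proposition~\ref{prop:obstruction} to each
block. This bounds $\Lambda$ independently of the block, which is impossible.
\end{proof}

\section{An iteration with bounded second derivatives}\label{sec:iteration}

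We work on $\T=\R^n/(2\pi\Z)^n$. Put $\lambda_k=2^k$ and
\[
 \|u\|_{k,s}=\max_{i\le s}\lambda_k^{-i}\sup|D^iu|.
\]
Let $S_k$ be the Fourier multiplier $\varsigma(\xi/\lambda_k)$, where
$\varsigma$ is smooth, radial, equal to one on $|\xi|\le1$, and supported
in $|\xi|\le2$. Put $\Delta_k=S_k-S_{k-1}$. We use Bernstein's inequality
and the standard bound
$\|(1-S_k)u\|_{k,s}\lesssim\lambda_k^{-s}\sup|D^su|$.

For a map $F$ and a symmetric tensor $h$, define
\[
 \cG(F)_{ij,pq}=\partial_{ij}F\cdot\partial_{pq}F,\qquad
 \cL(h)_{ij,pq}=-\tfrac12(\partial_{pq}h_{ij}+\partial_{ij}h_{pq}).
\]
Both are symmetric bilinear forms on symmetric matrices. Let $\cM$ be the
convex cone generated by the tensors $\eta^{\otimes4}$, $\eta\in\R^n$. It
is closed, and by Carath\'eodory's theorem each element is a sum of at most
$n^4$ such tensors.

Let $F_*$ have components $c\cos(\xi\cdot x)$ and $c\sin(\xi\cdot x)$, for
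$\xi=e_i$ and $\xi=e_i+e_j$, $i<j$. It is a \emph{free} embedding of $\T$:
its first and second derivatives are linearly independent at each point.
It induces a constant metric $g_*$, and we fix $c$ so that $2g_*<\delta$.

The iteration below is Nash's \cite{Nash1956}, with errors fed back as in
H\"ormander \cite{Hormander1976}. The spirals come from \cite{Nash1954};
see also \cite{Kallen1978}. The additional point is the estimate of $\cG$,
which does not require the Hessian increments to be summable.

\begin{proposition}\label{prop:iteration}
There are $N$, $\eps_0>0$, and $C$, depending only on $n$, with the
following property. For $k\ge k_0\ge2$, let $h_k$ be smooth symmetric
tensors, $\psi_k$ smooth functions, $m_k:\T\to\cM$ smooth maps, and
$d_k,\tau_k\ge0$, all zero for large $k$. Suppose that
\begin{enumerate}
\item[(i)] $d_{k_0}\ge\lambda_{k_0}^{-1}$,
$\|h_k\|_{k,4}\le\lambda_k^{-2}d_k$, and
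$\|\psi_k\|_{k,6}\le\lambda_k^{-4}d_k$;
\item[(ii)] $|m_k|\le\tau_k^2$ and $|Dm_k|\le\tau_k^2\lambda_kd_k$, and if
$\tau_k>0$, then $2^{(i-k)/4}\tau_i\le d_k$ for all $i<k$;
\item[(iii)] $\sum_k(d_k^{3/2}+\tau_k^3)\le\eps_0$, and
$\bigl|\sum_{k\le l}(\cL(h_k+D^2\psi_k)+m_k)\bigr|\le\eps_0$ for all $l$.
\end{enumerate}
Then there are smooth maps $F:\T\to\R^N$ with $|D^2F|\le C$ for which
$F^*\delta-g_*-\sum_kh_k$ is arbitrarily small in $C^{2,1/4}$.
\end{proposition}

\begin{proof}
Put
\[
 \bar d_k=\max_{i\le k}2^{(i-k)/4}d_i,\quad
 \bar\tau_k=\max_{i\le k}2^{(i-k)/4}\tau_i,\quad
 \sigma_k=\bar d_k+\bar\tau_k^2,\quad
 \beta_k=\bar d_k^{3/2}+\bar\tau_k^3.
\]
Then $\bar d_k\ge\lambda_k^{-1}$ and $\sum\beta_k\lesssim\eps_0$. Regard
$F_{k_0}=F_*$ as a map into $\R^N$. We define
$F_{k+1}=F_k+u_k$, where $u_k=v_k+w_k$.

The induction maintains two properties. First, the Gram matrix of all first
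and second derivatives of $F_k$ stays within a fixed small distance of that
of $F_*$. Second, for $i<k$,
\begin{equation}\label{eq:induction}
 \|v_i\|_{i,4}\le\Lambda\lambda_i^{-2}\sigma_i,\qquad
 \|w_i\|_{i,4}\lesssim\lambda_i^{-2}\tau_i.
\end{equation}
The constant $\Lambda\ge1$ is fixed below, and $\eps_0$ is chosen after it.
Dependence on $\Lambda$ is shown by a subscript. Put
\[
 a_k=\Lambda\sigma_k+\tau_k,\qquad
 a_k^*=\bar d_k+\sum_{i<k}2^{i-k}a_i\lesssim\Lambda\sigma_k+\bar\tau_k.
\]
If $\tau_k>0$, then (ii) improves this to $a_k^*\lesssim\Lambda\bar d_k$.
Treating the cases $\tau_k=0$ and $\tau_k>0$ separately, Young's inequality
gives
\begin{equation}\label{eq:young}
 a_ka_k^*+\sigma_ka_k+\tau_k^2\bar d_k^{1/2}\lesssim_\Lambda\beta_k.
\end{equation}

Let $\tilde F_k=S_kF_k$. Summing \eqref{eq:induction} yields
\begin{equation}\label{eq:smoothing}
 \lambda_k^2\|F_k-\tilde F_k\|_{k,4}
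 +\lambda_k^{-1}\|D^3\tilde F_k\|_{k,4}\lesssim a_k^*.
\end{equation}
Thus $\tilde F_k$ is uniformly free. Its first and second derivatives are
bounded in $\|\cdot\|_{k,4}$ by Bernstein's inequality. Let $O_k(x)$ be
their span.

\emph{The linear correction.} Given the earlier errors $e_i$, defined in
\eqref{eq:error}, set
\[
 f_k=h_k-S_k\sum_{i<k}e_i+S_{k-1}\sum_{i<k-1}e_i.
\]
Let $v_k\in O_k$ solve
\begin{equation}\label{eq:linear}
 \partial_i\tilde F_k\cdot v_k=-\tfrac12\partial_i\psi_k,\qquad
 \partial_{ij}\tilde F_k\cdot v_k=-\tfrac12(f_k+D^2\psi_k)_{ij}.
\end{equation}
We shall have $w_k\perp O_k$, so $u_k$ solves the same equations. They imply
$\partial_i\tilde F_k\cdot\partial_ju_k+\partial_j\tilde F_k\cdot\partial_iu_k=(f_k)_{ij}$.
Consequently, with $\odot$ the symmetrized inner product,
\begin{equation}\label{eq:error}
 e_k:=F_{k+1}^*\delta-F_k^*\delta-f_k
 =2D(F_k-\tilde F_k)\odot Du_k+u_k^*\delta.
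\end{equation}
For $i<k$, and $\eps_0$ so small that $\Lambda^2\sigma_i\le1$, this gives
\begin{equation}\label{eq:error-size}
 \lambda_i^2\|e_i\|_{i,3}\lesssim a_i(a_i+a_i^*)
 \lesssim\Lambda^2\sigma_i^2+\bar\tau_i^2\lesssim\sigma_i.
\end{equation}
Since $f_k-h_k=-S_ke_{k-1}-\Delta_k\sum_{i<k-1}e_i$, it follows that
\[
 \lambda_k^2\|f_k\|_{k,4}\lesssim d_k+\sum_{i<k}2^{i-k}\sigma_i
 \lesssim\sigma_k.
\]
Hence $\|v_k\|_{k,4}\lesssim\lambda_k^{-2}\sigma_k$, with a constant
independent of $\Lambda$. This fixes $\Lambda$.

\emph{The spirals.} Put $w_k=0$ if $\tau_k=0$. Otherwise drop the index $k$.
Cover $\T$ by a bounded-overlap grid of cubes with centers $x_\nu$ and side
comparable to $\ell=\lambda^{-1}\bar d^{-1/2}$. Take subordinate functions
with $\sum\chi_\nu^2=1$ and $|D^s\chi_\nu|\lesssim\ell^{-s}$. Write
$m(x_\nu)=\sum_{p\le n^4}c_{\nu p}^2\eta_{\nu p}^{\otimes4}$, with
$|\eta_{\nu p}|=1$ and $|c_{\nu p}|\lesssim\tau$. For each cube in turn,
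choose orthonormal vectors $z_{\nu p},z_{\nu p}'\in\R^N$ orthogonal to
$O(x_\nu)$ and to all vectors already chosen for overlapping cubes. This
is possible when $N$ is large in terms of $n$. Using local coordinates on
each cube, set
\[
 w^0=\lambda^{-2}\sum_{\nu,p}\chi_\nu c_{\nu p}
 \bigl(\cos(\lambda\eta_{\nu p}\cdot x)z_{\nu p}
 +\sin(\lambda\eta_{\nu p}\cdot x)z_{\nu p}'\bigr).
\]
Orthogonality and (ii) give
\begin{gather*}
 (w^0)^*\delta=\sum_{\nu,p}c_{\nu p}^2\bigl(\lambda^{-2}\chi_\nu^2\,
 \eta_{\nu p}\otimes\eta_{\nu p}
 +\lambda^{-4}\dd\chi_\nu\otimes\dd\chi_\nu\bigr),\\
 \cG(w^0)=m+O(\tau^2\bar d^{1/2}).
\end{gather*}
In particular $|D^2((w^0)^*\delta)|\lesssim\tau^2\bar d$.

Let $\Pi$ be the orthogonal projection onto $O^\perp$, and put $w=\Pi w^0$.
Then $\|w\|_{k,4}\lesssim\lambda^{-2}\tau$, as required. By
\eqref{eq:smoothing}, $\|D\Pi\|_{k,3}\lesssim_\Lambda\lambda\bar d$. Since
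$\Pi(x_\nu)$ fixes $z_{\nu p}$ and $z'_{\nu p}$, we get
$\|w-w^0\|_{k,4}\lesssim_\Lambda\lambda^{-2}\tau\bar d^{1/2}$. Therefore
\begin{equation}\label{eq:spiral}
 |\cG(w_k)-m_k|+|D^2(w_k^*\delta)|\lesssim_\Lambda\tau_k^2\bar d_k^{1/2}.
\end{equation}

\emph{The Gram matrix.} By \eqref{eq:smoothing},
\[
 \partial_{ij}F_k\cdot\partial_{pq}u_k
 =\partial_{pq}(\partial_{ij}\tilde F_k\cdot u_k)+O(a_ka_k^*).
\]
Replacing $u_k$ by $w_k$ changes $\cG(u_k)$ and $D^2(u_k^*\delta)$ by
$O_\Lambda(\sigma_ka_k)$. Combining these facts with \eqref{eq:young},
\eqref{eq:linear}, \eqref{eq:error}, and \eqref{eq:spiral}, we obtain
\[
 |\cG(F_{k+1})-\cG(F_k)-\cL(f_k+D^2\psi_k)-m_k|+|D^2e_k|
 \lesssim_\Lambda\beta_k.
\]
Now $\sum_{k\le l}f_k=\sum_{k\le l}h_k-S_l\sum_{i<l}e_i$. Thus (iii) gives
$|\cG(F_{l+1})-\cG(F_*)|\lesssim_\Lambda\eps_0$. Also
\begin{equation}\label{eq:metric}
 F_{l+1}^*\delta-g_*=\sum_{k\le l}h_k+e_l+(1-S_l)\sum_{i<l}e_i,
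\end{equation}
whose $C^1$ norm is $O(\sum\lambda_k^{-1}\sigma_k)$. The products
$\partial_iF\cdot\partial_{pq}F$ are the Christoffel symbols of the first
kind of $F^*\delta$, so this controls the rest of the Gram matrix. The
induction closes for small $\eps_0$, and $|D^2F_l|\le C$ for all $l$.

Finally, the data vanish for large $k$. With constants now depending on the
data, $a_i+a_i^*\lesssim\lambda_i^{-1/4}$, and \eqref{eq:error-size} gives
$|D^3e_i|\lesssim\lambda_i^{1/2}$. The last two terms of \eqref{eq:metric}
are therefore $O(\lambda_l^{-5/2})$ in $\|\cdot\|_{l,3}$, and hence
$O(\lambda_l^{-1/4})$ in $C^{2,1/4}$. Take $F=F_{l+1}$ with $l$ large.
\end{proof}

\section{Local immersions}\label{sec:local}

Over $L$ consecutive dyadic frequencies, the trivial bound for
$\sum\cL(h_k)$ has order $L$. In dimension three, the terms $D^2\psi_k$
give a power saving in the upper bound. The analytic input is the
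following estimate, proved in Appendix~\ref{app:multiplier}.

\begin{lemma}\label{lem:multiplier}
Let $\bq:\R^3\to\R^6$ be a homogeneous quadratic map whose coefficients have
norm comparable to one. Let $\zeta\in C_c^\infty(\R^3\setminus\{0\})$,
$\Theta\in C_c^\infty(\R^6)$, and $0<s\lesssim1$. The inverse Fourier
transform of $\zeta\,\Theta(\bq/s)$ has $L^1$ norm at most
$C(\zeta,\Theta)s^{-1/2}$.
\end{lemma}

For a symmetric bilinear form $Y$, write $Y_+$ for its positive part. The
potential $|Y_+|^2$ used next is that of Blackwell's approachability
theorem \cite{Blackwell1956}.

\begin{lemma}\label{lem:one-sided}
Let $n=3$ and $L\ge2$. Let $I$ consist of at most $L$ consecutive integers
$k$, with $\lambda_k\ge L$. Suppose that $h_k$ has Fourier support in
$\lambda_k/2\le|\xi|\le2\lambda_k$ and $|h_k|\le\lambda_k^{-2}$. Then there
are smooth functions $\psi_k$ with
\[
 \|\psi_k\|_{k,6}\lesssim L^{3/8}\lambda_k^{-4},\qquad
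 \Bigl|\Bigl(\sum_{k\in I}\cL(h_k+D^2\psi_k)\Bigr)_+\Bigr|
 \lesssim L^{7/8}(\log L)^{1/2}.
\]
\end{lemma}

\begin{proof}
First fix $k$ and a constant positive semidefinite form $Q$ with $|Q|=1$.
Write $Q=\sum_{i=1}^6q_i\otimes q_i$ with symmetric matrices $q_i$. Put
$\bq(z)=(q_i:z\otimes z)_i$ and $\mathbf f=(q_i:h_k)_i$. Fix an even
$\theta\in C_c^\infty(\R^6)$ equal to one near zero, and let
$s_0=L^{-1/4}$. With $z=\xi/\lambda_k$, define $\psi^Q$ by
\[
 \widehat{\psi^Q}(\xi)=\lambda_k^{-2}\bigl(1-\theta(\bq(z)/s_0)\bigr)
 \frac{\bq(z)\cdot\widehat{\mathbf f}(\xi)}{|\bq(z)|^2}.
\]
The Fourier transform of $Q\cdot\cL(h_k+D^2\psi^Q)$ is then
$\lambda_k^2\theta(\bq/s_0)\,\bq\cdot\widehat{\mathbf f}$. The symbol
$\theta(\bq/s_0)\bq$ has the form $s_0\Theta(\bq/s_0)$. The symbol
$(1-\theta(\bq/s_0))\bq/|\bq|^2$ is a sum of terms $s^{-1}\Theta(\bq/s)$
over $s=s_0,2s_0,\ldots$, with
$\Theta(y)=(\theta(y/2)-\theta(y))y/|y|^2$. Only terms with $s\lesssim1$
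contribute on the Fourier support. Lemma~\ref{lem:multiplier} gives
\begin{equation}\label{eq:frozen}
 |Q\cdot\cL(h_k+D^2\psi^Q)|\lesssim s_0^{1/2}=L^{-1/8},\qquad
 \lambda_k^4\|\psi^Q\|_{k,6}\lesssim s_0^{-3/2}=L^{3/8}.
\end{equation}

Split $I$ into residue classes modulo $p=\lceil\log_2L\rceil$, and treat
each class in increasing order. At index $k$, let $Y$ be the sum of the
earlier terms $\cL(h_i+D^2\psi_i)$ in the class. Then
$|DY|\lesssim L^{3/8}\lambda_k/L$. Take a standard partition of unity
$\chi_\nu$ on cubes with centers $x_\nu$ and side comparable to
$L^{1/2}/\lambda_k$. The map $Y\mapsto Y_+$ is $1$-Lipschitz, so $Y_+$
varies by $O(1)$ on each cube. Choose $Q_\nu$ as above with
$Y_+(x_\nu)=|Y_+(x_\nu)|Q_\nu$, and put
\[
 \psi_k=\sum_\nu\chi_\nu\psi^{Q_\nu},\qquad Z=\cL(h_k+D^2\psi_k).
\]
The bound for $\psi_k$ follows from \eqref{eq:frozen}, and
$|Z|\lesssim L^{3/8}$. Terms in which a derivative falls on $\chi_\nu$
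contribute $O(L^{3/8-1/2})$ to $Z$. Hence
\[
 Y_+\cdot Z\le CL^{-1/8}\sup|Y_+|+CL^{3/8}.
\]
The number $|(Y+Z)_+|$ is the distance from $Y+Z$ to the negative
semidefinite cone, which contains $Y-Y_+$. Therefore
\[
 |(Y+Z)_+|^2\le|Y_++Z|^2\le|Y_+|^2+CL^{-1/8}\sup|Y_+|+CL^{3/4}.
\]
Let $y$ be the largest value of $|Y_+|$ over all points and all partial sums
in the class. There are $O(L/p)$ terms, so
$y^2\lesssim(L/p)(L^{-1/8}y+L^{3/4})$. Thus $y\lesssim L^{7/8}p^{-1/2}$.
Add the estimates for the $p$ classes.
\end{proof}

We use two classical results. Hilbert's theorem \cite{Hilbert1888} says
that a nonnegative quartic form in three variables is a sum of squares of
quadratic forms. By duality, when $n=3$, a totally symmetric four-tensor
which is positive semidefinite on symmetric matrices belongs to $\cM$.
G\"unther's perturbation theorem \cite{Guenther1989}, applied to $F_*$,
says that if a smooth symmetric tensor $e$ is sufficiently small in
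$C^{2,1/4}(\T)$, then $g_*+e$ is induced by a smooth map $F'$ with
$\|F'-F_*\|_{C^{2,1/4}}\lesssim\|e\|_{C^{2,1/4}}$.

\begin{proposition}\label{prop:local}
Assume either that \textup{(a)} $\omega$ is Dini, or that \textup{(b)}
$n=3$ and $\omega=\omega_\alpha$ with $11/12<\alpha\le1$. There are
$\eps,C>0$ and $N_1=N_1(n)$ with the following property. Let $h$ be a smooth
symmetric tensor on $\T$ with
\[
 |h|\le\eps,\qquad
 |\Delta_kh|\le\lambda_k^{-2}\omega(\lambda_k^{-1})\quad(k\ge1).
\]
In case \textup{(b)}, suppose also that
$|\cC(h)(x)-\cC(h)(y)|\le\omega(|x-y|)$. Then $\delta+h$ is induced by a
smooth map $\R^n\to\R^{N_1}$ whose Hessian is bounded by $C$.
\end{proposition}

\begin{proof}
We fix a large $k_0$, then $\eps$, and finally $k_1>k_0$. Only $k_1$ will
depend on $h$. Put $h_{k_0}=S_{k_0}h$ and $h_k=\Delta_kh$ for
$k_0<k\le k_1$. Take $d_{k_0}=\lambda_{k_0}^{-1}$, which satisfies (i) of
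Proposition~\ref{prop:iteration} for small $\eps$. Data not specified below
are zero.

In case (a), take $d_k=C\omega(\lambda_k^{-1})$ for $k_0<k\le k_1$. The Dini
condition makes $\sum d_k$ small for large $k_0$, uniformly in $k_1$.
This verifies the hypotheses of Proposition~\ref{prop:iteration}.

In case (b), write $3\alpha=11/4+\kappa$, so that $0<\kappa\le1/4$. Take
$k_0=j_0^3$ and $k_1=j_1^3$, and put $I_j=\{k:j^3<k\le(j+1)^3\}$. On $I_j$
we have $\omega(\lambda_k^{-1})\lesssim j^{-3\alpha}$. For $j_0\le j<j_1$,
apply Lemma~\ref{lem:one-sided} with $L=7j^2$, after dividing by this
amplitude. It gives functions $\psi_k$ satisfying (i) with
\[
 d_k=Cj^{-2-\kappa}\qquad(k\in I_j).
\]
Use the same formula for $d_k$ when $j=j_1,j_1+1$. The sum
$Y_j=\sum_{k\in I_j}\cL(h_k+D^2\psi_k)$ satisfies
\[
 |Y_j|\lesssim j^{-\kappa},\qquad|DY_j|\lesssim\lambda_{(j+1)^3},\qquad
 |(Y_j)_+|\lesssim j^{-1-\kappa}(\log j)^{1/2}\lesssim j^{-1-\kappa/2}.
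\]

Let $\Sym$ denote total symmetrization. The difference $Y-\Sym Y$ is a
linear function of the numbers $Y_{ip,jq}-Y_{iq,jp}$. For $Y=\cL(f)$, these
are, up to sign, the entries of $\cC(f)$. Since $\cC(D^2\psi)=0$, the
pointwise hypothesis gives
\[
 |Y_j-\Sym Y_j|\lesssim|(S_{(j+1)^3}-S_{j^3})\cC(h)|\lesssim j^{-3\alpha}.
\]
The tensor $\Omega=\Sym(\delta\otimes\delta)$ is positive definite on
symmetric matrices. For a large fixed $C$, the totally symmetric tensor
\[
 Y_j'=Cj^{-1-\kappa/2}\Omega-\Sym Y_j
\]
is therefore positive semidefinite. By Hilbert's theorem it takes values
in $\cM$. Moreover, $|Y_j'|\lesssim j^{-\kappa}$ and
$|Y_j+Y_j'|\lesssim j^{-1-\kappa/2}$.

We add $Y_j'$ in small pieces at frequencies in $I_{j+2}$. Let
$p_j=\lceil12\log_2j\rceil$ and $n_j=\lfloor j^2/p_j\rfloor$, and set
\[
 m_k=Y_j'/n_j,\qquad\tau_k^2=Cj^{-2-\kappa}\log j
 \qquad\text{for }k=(j+2)^3+ip_j,\quad1\le i\le n_j.
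\]
For these $k$ we have $|m_k|\le\tau_k^2\le1$ and
$|Dm_k|\lesssim2^{-j^2}\lambda_k$. Any earlier index with nonzero $\tau$ is
at most $k-p_j$, and $2^{-p_j/4}\le j^{-3}\le d_k$. Thus (ii) holds for
large $j_0$. Next,
\[
 \sum_{k>k_0}(d_k^{3/2}+\tau_k^3)
 \lesssim\sum_{j\ge j_0}j^{-1-3\kappa/2}(\log j)^{3/2}.
\]
A partial sum in (iii) consists of the initial term, complete expressions
$Y_j+Y_j'$, and contributions from at most three unfinished values of $j$.
It is therefore
\[
 O\Bigl(\lambda_{k_0}^{-1}+\sum_{j\ge j_0}j^{-1-\kappa/2}+j_0^{-\kappa}\Bigr).
\]
Hence (iii) holds for large $j_0$, uniformly in $j_1$.

In both cases $\sum h_k=S_{k_1}h$, which tends to $h$ in $C^3$ because $h$
is smooth. Proposition~\ref{prop:iteration} thus supplies $F$ with
$|D^2F|\le C$ for which $e=g_*+h-F^*\delta$ is as small as we wish in
$C^{2,1/4}$. Realize $g_*+e$ by G\"unther's theorem and $\delta-2g_*$ by a
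linear map. The direct sum of the three maps induces $\delta+h$.
\end{proof}

\section{Global embeddings}\label{sec:global}

We patch the local maps by the standard device of multiplying
sphere-valued maps by cutoffs; for related reductions see
\cite{Nash1956,Gromov1986,Petrunin2024}.

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
In case (a), add $\sqrt t$ to $\omega$. In case (b), let
$\omega=\omega_\alpha$. In both cases $\sqrt t\lesssim\omega(t)$ for $t\le1$.

Anderson's theorem \cite{Anderson1990} says that bounded Ricci curvature and
positive injectivity radius give harmonic charts of uniform size with
uniform $C^{1,1/2}$ bounds on $g$. In these charts
\cite[Lemma~4.1]{DeTurckKazdan1981},
\begin{equation}\label{eq:harmonic}
 g^{ab}\partial_{ab}g_{ij}=-2\Ric_{ij}+g^{-1}*g^{-1}*Dg*Dg.
\end{equation}
Interior elliptic estimates also bound $g$ in $W^{2,2n}$. Multiply $g$ by a
large constant, which does not affect the conclusion. For any prescribed
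$\eps_1>0$, we may then assume that each point is the center of a harmonic
chart onto the Euclidean ball $B_{10}$, in which
\[
 \|g-\delta\|_{C^{1,1/2}}+\|g-\delta\|_{W^{2,2n}}+\sup|\Ric|\le\eps_1.
\]
We may also assume that the components of $\Ric$ have mean oscillation, or
in case (b) oscillation, at most $\eps_1\omega(t)$ on balls of radius $t$.
Harmonic functions solve $g^{ab}\partial_{ab}u=0$. By Schauder estimates,
the transition maps therefore have uniform interior $C^{3,1/2}$ bounds.

Take the charts centered at the points $x_j$ of a maximal $1$-separated set.
Normalizing a fixed bump function gives smooth $\chi_j$, supported in the
ball $B_2$ of chart $j$, with $\sum\chi_j^2=1$ and uniform $C^{3,1/2}$ bounds.
The indices can be divided into a number of classes, depending only on $n$,
so that the supports in each class are disjoint.

Let $r>0$ be small, let $E:M\to\R^{2n+1}$ be a smooth embedding, and fix
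$x_0\in M$. Define
\[
 \Phi=\Bigl(s,\ sE,\ r\sum_jd(x_0,x_j)\chi_j^2\Bigr),\qquad
 s=\sum_js_j\chi_j^2.
\]
This is a proper embedding for any positive numbers $s_j$. Choose them so
small that $D\Phi$ has $C^{2,1/2}$ norm $O(r)$ on the ball $B_3$ of each
chart. The last component already has this property, since
$\sum\chi_j^2=1$. Set
\[
 g'=g-\Phi^*\delta-r^2\sum_j\dd\chi_j\otimes\dd\chi_j.
\]
Then $g'-g=O(r^2)$ in $C^{2,1/2}$ on these balls.

Fix a chart and a cutoff $\chi$ supported in $B_3$ and equal to one on
$B_2$. Extend $h=\chi(g'-\delta)$ and $h^0=\chi(g-\delta)$ periodically. We
check the hypotheses of Proposition~\ref{prop:local}. Extend $g^{ab}$ from
$B_3$ to a periodic Lipschitz matrix close to $\delta$. By
\eqref{eq:harmonic}, the field $f=g^{ab}\partial_{ab}h^0$ equals
$-2\chi\Ric$ plus a term of $C^{1/2}$ norm $O(\eps_1)$. Its mean oscillation
on balls of radius $t$ is thus $O(\eps_1\omega(t))$. Freezing the
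coefficients at $x$ gives
\[
 \Delta_kh^0(x)=\lambda_k^{-2}\int\lambda_k^nK_x(\lambda_k(x-y))
 \bigl[f(y)+(g^{ab}(x)-g^{ab}(y))\partial_{ab}h^0(y)\bigr]\,\dd y,
\]
where the kernels $K_x$ have integral zero and are uniformly bounded in the
Schwartz class. In the first term, subtract the average of $f$ on the ball
of radius $\lambda_k^{-1}$ about $x$ and sum over dyadic annuli. Since
$\omega(2^it)\le2^i\omega(t)$, that part of the integral is
$O(\eps_1\omega(\lambda_k^{-1}))$. The second part is
$O(\eps_1\lambda_k^{-1/2})$ by H\"older's inequality and the $W^{2,2n}$
bound. Hence
\[
 |\Delta_kh|\lesssim(\eps_1+r^2)\lambda_k^{-2}\omega(\lambda_k^{-1}).
\]
In case (b), $\Rm$ is an algebraic function of $g$ and $\Ric$ because $n=3$.
By \eqref{eq:curv}, $\cC(h)$ then has modulus of continuity
$O((\eps_1+r^2)\omega)$.

Fix $\eps_1$ and $r$ small. Proposition~\ref{prop:local} gives smooth
isometric immersions of $(B_2,g')$ into $\R^{N_1}$ with uniformly bounded
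Hessians. Compose each coordinate function with
$t\mapsto\varrho(\cos(t/\varrho),\sin(t/\varrho))$, where
$\varrho=r/\sqrt{N_1}$. The resulting maps $F_j$ are still isometric, have
uniformly bounded Hessians, and satisfy $|F_j|=r$. Consequently
\[
 (\chi_jF_j)^*\delta=\chi_j^2g'+r^2\,\dd\chi_j\otimes\dd\chi_j.
\]
Add the maps $\chi_jF_j$ within each class. Let $F$ be the direct sum of
these finitely many maps and $\Phi$. Then $F^*\delta=g$, and $F$ is a proper
embedding because $\Phi$ is one. Its coordinate Hessians and the Christoffel
symbols are uniformly bounded. Hence $A=\nabla\dd F$ is bounded.
\end{proof}

\appendix
\section{Proof of the multiplier estimate}\label{app:multiplier}

We use the usual decomposition into sectors of square-root aperture
\cite[Chapter~IX]{Stein1993}. The point to check is uniformity in $\bq$,
including degenerate quadratic maps.

\begin{proof}[Proof of Lemma~\ref{lem:multiplier}]
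We may assume that $s$ is small. Take a smooth homogeneous partition of
unity subordinate to sectors of aperture comparable to $s^{1/2}$, with
bounded overlap. Call a sector active if it meets the support of
$\zeta\,\Theta(\bq/s)$.

In an active sector choose orthonormal coordinates $(\eta,\xi_3)$,
$\eta\in\R^2$, whose third axis passes through a point of that support. Then
\[
 \bq(\eta,\xi_3)=\xi_3^2\bq(e_3)+\xi_3\Gamma\eta+\bq(\eta,0),\qquad
 |\bq(e_3)|\lesssim s,\qquad|\eta|\lesssim s^{1/2},
\]
for a linear map $\Gamma$. Rotate $\eta$ so that $\Gamma e_1\perp\Gamma e_2$.
On the support we have $|\Gamma\eta|\lesssim s$, and therefore
\[
 |\eta_i|\lesssim\rho_i:=\min\{s^{1/2},s/|\Gamma e_i|\}.
\]
In the variables $(\eta_1/\rho_1,\eta_2/\rho_2,\xi_3)$, the polynomial
$\bq/s$ has bounded coefficients. The localized multiplier thus has bounded
support and bounded derivatives of every order in these variables. The $L^1$
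norm of an inverse Fourier transform is invariant under linear changes of
variable. Hence each active sector contributes $O(1)$.

It remains to count the active sectors. Let $q$ be a component of $\bq$ with
norm comparable to one, and fix an annulus containing $\supp\zeta$. On the
part of an active sector in this annulus, homogeneity and Taylor's formula
give $|q|\lesssim s+s^{1/2}|\nabla q|$. This part is therefore contained in
\[
 \{|\nabla q|\le s^{1/2}\}\cup\bigcup_{i=1}^3\{|q|\le Cs^{1/2}|\partial_iq|\}.
\]
Within the annulus, the first set has volume $O(s^{1/2})$ because $\nabla q$
is a linear map of norm comparable to one. On almost every line parallel to
$e_i$, parametrized by $t$, we have $|\partial_iq/q|\le\sum|t-z|^{-1}$,
where $z$ runs over at most two complex roots. The $i$th set meets such a
line in length $O(s^{1/2})$, so it also has volume $O(s^{1/2})$ within the
annulus. Each sector occupies volume comparable to $s$. There are thus
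$O(s^{-1/2})$ active sectors.
\end{proof}

\end{document}
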